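\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\PT}{\mathcal{PT}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{On the $\PT$-symmetric $-\phi^4$ field in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $\PT$-symmetric $-\phi^4$ model is defined by integrating each lattice variable along a complex contour. We show that, in any dimension, this oscillatory integral equals a positive one, taken over the Gaussian potentials for which a Schr\"odinger operator is positive. On the two-dimensional torus we deduce that the partition function and all the Schwinger functions have a continuum limit, for every value of the coupling and of the mass. The limit has the expected perturbation series and a nonzero one-point function.
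\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma\subset\C$ be the broken line which comes from $e^{-3\pi i/4}\infty$ to the origin and leaves towards $e^{-\pi i/4}\infty$. For $g>0$ and $A$ a real symmetric $n\times n$ matrix, the integral
\begin{equation}\label{eq:int}
\int_{\Gamma^n}\exp\Bigl(-\frac12\,\phi\cdot A\phi+\frac g8\sum_x\phi_x^4-i\,\eta\cdot\phi\Bigr)\,d\phi
\end{equation}
converges, although the quartic term has the wrong sign. When $A$ is a lattice operator $-\Delta+\text{const}$, this is the Euclidean $\PT$-symmetric $-\phi^4$ model with source $\eta$. It goes back to Bender--Boettcher~\cite{BB98} and Bender--Milton--Savage~\cite{BMS00}. Two cases are well understood.

\smallskip\noindent(i)
In dimension zero, that is for $n=1$, the partition function is a sum of Bessel functions (see~\cite{ABS22}).

\smallskip\noindent(ii)
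In dimension one the model describes the $-x^4$ oscillator. Buslaev--Grecchi~\cite{BG93} and Jones--Mateo~\cite{JM06} showed that it is isospectral to a self-adjoint quartic oscillator.

\smallskip
The problem of turning \eqref{eq:int} into a conventional real integral in higher dimension was posed in~\cite{BBC06}. Ai--Bender--Sarkar~\cite{ABS22} proposed to compute the model from the analytic continuation of the usual $\phi^4$ theory. That continuation, studied rigorously at small coupling in~\cite{GK85}, replaces $\Gamma$ by a rotated straight line, and the two contours were found to give different answers in~\cite{LWPR23}. The integral \eqref{eq:int} itself has a sign problem~\cite{Rom23}, and in dimension two it has recently been approached by tensor networks~\cite{HK26} and by variational computations~\cite{Rom26}. To our knowledge, in dimension greater than one it has not been proved to have a continuum limit at any coupling, nor even to be nonzero for $\eta=0$.

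\medskip

We answer two of these questions.

\smallskip\noindent(iii)
In any dimension, for $\eta\ge0$, the integral \eqref{eq:int} equals
\[
(2\pi)^{n/2}\,\E\Bigl[\mathbf 1_{\{A+v>0\}}\det(A+v)^{-1/2}\,e^{-\frac12\eta\cdot(A+v)^{-1}\eta}\Bigr],
\]
where $v$ is a diagonal matrix with independent centered Gaussian entries of variance $g$ (Theorem~\ref{thm:pos}).

\smallskip\noindent(iv)
On the two-dimensional torus the continuum limit exists at every coupling, and its one-point function is nonzero, as predicted in~\cite{BMS00,BMY01}.

\medskip

To make (iv) precise, set $\TT=\R^2/\Z^2$. Other side lengths reduce to this one by scaling. For $N\ge3$ odd, let $\Lambda_N=(N^{-1}\Z/\Z)^2$ and write $\int f=N^{-2}\sum_{x\in\Lambda_N}f(x)$. Fix $m>0$, $g>0$ and $b\in\R$. Set
\[
\Delta f(x)=N^2\sum_{y\sim x}(f(y)-f(x)),\qquad K_N=m^2-\Delta,\qquad c_N=\tr K_N^{-1}.
\]
With the Wick powers $\wick{\phi^2}=\phi^2-c_N$ and $\wick{\phi^4}=\phi^4-6c_N\phi^2+3c_N^2$, the action is
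\[
\mathcal A_N(\phi)=\int\Bigl(\frac12\,\phi K_N\phi+\frac b2\,\wick{\phi^2}-\frac g8\,\wick{\phi^4}\Bigr).
\]
For $f\in L^2(\TT;\R)$ put $\phi(f)=\int\phi f_N$, where $f_N$ is the Fourier series of $f$ truncated to $I_N=\{k\in\Z^2\colon |k|_\infty<N/2\}$. Define
\[
Z_{N,n}(f_1,\dots,f_n)=
\frac{\int_{\Gamma^{\Lambda_N}}\phi(f_1)\cdots\phi(f_n)\,e^{-\mathcal A_N(\phi)}\,d\phi}
{\int_{\R^{\Lambda_N}}e^{-\frac12\int\phi K_N\phi}\,d\phi}.
\]
The partition function is $Z_N=Z_{N,0}$, and the Schwinger functions are $S_{N,n}=Z_{N,n}/Z_N$.

\begin{theorem}\label{thm:main}
Let $m>0$, $g>0$ and $b\in\R$ be arbitrary.
\begin{itemize}
\item[(a)] The numbers $Z_N$ are positive and converge to some $Z\in(0,\infty)$ as $N\to\infty$.
\item[(b)] For every $n$, the forms $S_{N,n}$ converge in norm to a bounded, translation invariant $n$-linear form $S_n$ on $L^2(\TT;\R)$. The form $i^nS_n$ is real.
\item[(c)] One has $S_1(f)=-i\alpha\int_\TT f$ with $\alpha>0$.
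\item[(d)] For $b=0$ and $g\to0$, the Feynman series of the $\phi^4_2$ model at coupling $-g/8$ are asymptotic to $Z$ and $S_n$. In particular, $\alpha$ vanishes to all orders in $g$, and the limit is not Gaussian for small $g$.
\end{itemize}
\end{theorem}

This is the counterpart for the wrong sign of Nelson's finite volume construction of $\phi^4_2$~\cite{Nel66}. We do not treat the infinite volume limit.

Statement (iii) is obtained by inverting a Laplace transform which Sabot, Tarr\`es and Zeng~\cite{STZ17} computed in their study of reinforced jump processes. It reduces Theorem~\ref{thm:main} to a question about the Schr\"odinger operator with white noise potential, conditioned to be positive. The difficulty is that the weight $\det^{-1/2}$ is singular on the boundary of the conditioning event, and that the odd Schwinger functions come entirely from this boundary. We therefore need lower bounds for the spectral gap and for the determinant with its first eigenvalue removed. We prove crude ones on each lattice, and make them uniform by Nelson's device of comparing two cutoffs.

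\medskip

The paper is arranged in the following way.

Section~\ref{se:laplace} proves (iii), and Section~\ref{se:model} specializes it to the torus.

Section~\ref{se:noise} contains the estimates on white noise. They are used in Section~\ref{se:det} to show that the resolvent and the renormalized determinant converge, with a polynomial rate.

Sections~\ref{se:lattice} and~\ref{se:uniform} give the lower bounds for the gap and the determinant.

Parts (a)--(c) of Theorem~\ref{thm:main} are proved in Section~\ref{se:limit}, and part (d) in Section~\ref{se:pert}.

Appendix~\ref{se:transfer} deduces from (iii) that the lattice model has a real ground state energy in any dimension.

\section{A Laplace transform on positive matrices}\label{se:laplace}

Throughout this section $A$ is a real symmetric $n\times n$ matrix whose off-diagonal entries are $\le0$.

\medskip

Identify $v\in\R^n$ with a diagonal matrix. For $\eta\in[0,\infty)^n$ set
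\[
\Phi_\eta(v)=\det(A+v)^{-1/2}\,e^{-\frac12\eta\cdot(A+v)^{-1}\eta}
\]
if $A+v$ is positive definite, and $\Phi_\eta(v)=0$ otherwise. The next formula is due to~\cite{STZ17} for $\eta=0$, and to~\cite{LW20,SZ19} in general. We recall the inductive proof in our normalization.

\begin{lemma}\label{lem:STZ}
For $\theta\in(0,\infty)^n$ one has
\[
\int_{\R^n}\Phi_\eta(v)\,e^{-\frac12\theta\cdot(A+v)\theta}\,dv=\frac{(2\pi)^{n/2}\,e^{-\eta\cdot\theta}}{\theta_1\cdots\theta_n}.
\]
\end{lemma}

\begin{proof}
For $n=1$ this is the classical formula
$\int_0^\infty u^{-1/2}e^{-\theta^2u/2-\eta^2/2u}du=\sqrt{2\pi}\,e^{-\eta\theta}/\theta$.
In general, write $A+v=\bigl(\begin{smallmatrix}B&-w\\-{}^tw&h\end{smallmatrix}\bigr)$ with $w\ge0$, and $\eta=(\eta',\eta_n)$. This matrix is positive if and only if $B>0$ and $u=h-w\cdot B^{-1}w>0$. Its determinant is $u\det B$, and
\[
\eta\cdot(A+v)^{-1}\eta=\eta'\cdot B^{-1}\eta'+(\eta_n+w\cdot B^{-1}\eta')^2/u.
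\]
The entries of $B^{-1}$ are nonnegative, so the case $n=1$ computes the integral in $u$. What remains is the integral for $n-1$, with $\eta'+\theta_nw$ in place of $\eta$, multiplied by $\sqrt{2\pi}\,\theta_n^{-1}e^{\theta_n(w\cdot\theta'-\eta_n)}$.
\end{proof}

\begin{theorem}\label{thm:pos}
For $g>0$ and $\eta\in[0,\infty)^n$, the integral \eqref{eq:int} equals $(2\pi)^{n/2}\,\E\,\Phi_\eta(v)$, where the $v_x$ are independent centered Gaussian variables of variance $g$. In particular, it is positive.
\end{theorem}

\begin{proof}
Put $\theta_x=\sqrt{2s_x}$. Lemma~\ref{lem:STZ} reads
\begin{equation}\label{eq:lap}
\frac{e^{\frac12\theta\cdot A\theta-\eta\cdot\theta}}{\theta_1\cdots\theta_n}=(2\pi)^{-n/2}\int\Phi_\eta(v)\,e^{-s\cdot v}\,dv.
\end{equation}
Since $\Phi_\eta\ge0$, the integral converges absolutely when all $\operatorname{Re}s_x>0$, and \eqref{eq:lap} holds there by analytic continuation.

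As in~\cite{JM06}, deform $\Gamma$ to the hyperbola $\phi=-i\sqrt{2s}$, $s\in1+i\R$, which has the same asymptotic directions. On it $\phi=-i\theta$, $\phi^4=4s^2$ and $d\phi=ds/i\theta$. Thus \eqref{eq:int} is the integral of the left hand side of \eqref{eq:lap} against $\prod_xe^{gs_x^2/2}\,ds_x/i$. We conclude by Fubini's theorem and the formula
\[
\frac1i\int_{1+i\R}e^{gs^2/2-sv}\,ds=2\pi\cdot\frac{e^{-v^2/2g}}{\sqrt{2\pi g}}.\qedhere
\]
\end{proof}

\section{The model on the torus}\label{se:model}

We now apply Theorem~\ref{thm:pos} to $\mathcal A_N$, and single out the mean value of the potential as a separate variable.

\medskip

The functions $e_k(x)=e^{2\pi ik\cdot x}$, $k\in I_N$, form an orthonormal basis of $L^2(\Lambda_N)$. Through them we identify $L^2(\Lambda_N)$ with $\ell^2(I_N)\subset\ell^2(\Z^2)=L^2(\TT)$. Operators on $\ell^2(I_N)$ are extended by zero. We write $\|\cdot\|_p$ for the norm of $L^p(\Lambda_N)$, $\Sch_p$ for the Schatten classes, and $\br k=(1+|k|^2)^{1/2}$.

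Let $\zeta(k)$, $k\in\Z^2\setminus\{0\}$, be standard complex Gaussian variables, independent except that $\zeta(-k)=\overline{\zeta(k)}$. Put $\zeta(0)=0$ and $\xi_N=\sum_{k\in I_N}\zeta(k)e_k$. With $\gamma=\sqrt g$, set
\[
H_N=K_N+\gamma\xi_N+gc_N,\qquad
D_N(z)=\frac{\det(H_N+z)}{\det K_N}\,e^{-c_Nz-gc_N^2/2}.
\]

\begin{notation}
Let $\lambda_N$ be the lowest eigenvalue of $H_N$. By the Perron--Frobenius theorem it is simple, with an eigenfunction $\psi_N>0$ of norm one. Let $\lambda_N+\mu_N$ be the second eigenvalue. For $t\ge0$ set
\[
d_N(t)=D_N(t-\lambda_N)/t,\qquad F_N(t)=p(t-\lambda_N)\,d_N(t)^{-1/2},
\]
where $p$ is the Gaussian density of mean $b$ and variance $g$. The function $d_N$ is smooth and positive up to $t=0$. For a real function $\eta$, let $\eta^\perp$ be its component orthogonal to $\psi_N$, and set
\[
a_N=\br{\psi_N,\eta},\qquad q_N(t)=\br{\eta^\perp,(H_N-\lambda_N+t)^{-1}\eta^\perp}.
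\]
\end{notation}

Let $Z_N(\eta)$ be defined like $Z_N$, with the factor $e^{-i\int\eta\phi}$ inserted in the numerator. It is an entire function of $\eta$.

\begin{proposition}\label{pro:rep}
If $\eta\ge0$ on $\Lambda_N$, then
\[
Z_N(\eta)=\E\int_0^\infty t^{-1/2}\,e^{-a_N^2/2t}\,e^{-q_N(t)/2}\,F_N(t)\,dt.
\]
\end{proposition}

\begin{proof}
Write $c=c_N$. After the substitution $\phi\to N\phi$, apply Theorem~\ref{thm:pos} with matrix $A=K_N+b+\frac32gc$ and coupling $gN^2$. The constant terms of the action give the factor $e^{bc/2+3gc^2/8}$. The potential $v$ has the law of $\gamma\xi_N+v_0$, with $v_0$ an independent centered Gaussian constant of variance $g$. So $A+v=H_N+z$, where $z=b+\frac12gc+v_0$ has density
\[
p(z-gc/2)=p(z)\,e^{c(z-b)/2-gc^2/8}.
\]
Collecting the factors,
\[
Z_N(\eta)=\E\int_{-\lambda_N}^\infty p(z)\,D_N(z)^{-1/2}\,e^{-\frac12\br{\eta,(H_N+z)^{-1}\eta}}\,dz.
\]
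It remains to put $z=t-\lambda_N$.
\end{proof}

From now on $C$ denotes deterministic constants. They may depend on $m$, $b$, an upper bound for $g$, and the order of the derivatives under consideration, but not on $N$ or $t$.

\section{White noise}\label{se:noise}

Here we construct one random variable $\Xi$ which bounds all the random quantities that we shall meet.

\medskip

The eigenvalue of $-\Delta$ on $e_k$ is $4N^2\sum_j\sin^2(\pi k_j/N)$. For $k\in I_N$ it lies between $16|k|^2$ and $4\pi^2|k|^2$, and it equals $4\pi^2|k|^2+O(|k|^4N^{-2})$. Thus $c_N\le C\log N$. Let $R_N=K_N^{-1/2}$, with eigenvalues $r_N(k)$. For $N\le N'$ and $k\in\Z^2$ one has
\begin{equation}\label{eq:r}
r_N(k)\le C\br k^{-1},\qquad |r_N(k)-r_{N'}(k)|\le CN^{-1/32}\br k^{-31/32}.
\end{equation}

Fix a total order $\prec$ on $\Z^2$ such that $|l|<|k|$ implies $l\prec k$. Denote by $[k]\in I_N$ the residue of $k$ modulo $N$. Let $T_N$ be the strictly triangular matrix
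\[
T_N(k,l)=r_N(k)\,r_N(l)\,\zeta([k-l])\,\mathbf 1_{\{l\prec k\}},
\]
so that $R_N\xi_NR_N=T_N+T_N^*$. Set
\[
Q_N=c_NR_N^2-T_N^*T_N,\qquad \tau_N=\tr T_N^*T_N-c_N^2/2.
\]
Let $J$ be the diagonal operator with entries $\br k^{1/16}$, and consider
\[
X_N=(J^{-2}T_N,\ J^{-1}T_NJ^2,\ J^2Q_NJ^2,\ \tau_N)\in\Sch_2\times\Sch_4\times\Sch_2\times\R.
\]

Say that $B$ is a \emph{Gaussian matrix of level $N$} if $B(k,l)=u(k,l)\zeta([k-l])$, where the coefficient $u$ is real, deterministic and supported on $\{k,l\in I_N,\ l\prec k\}$. If $B,B'$ have the same level, then $\E B^*B'$ is diagonal with entries $\sum_ku(k,l)u'(k,l)$.

\begin{lemma}\label{lem:wick}
Let $B,B'$ be Gaussian matrices of the same level, with coefficients bounded by $\br k^{-7/8}\br l^{-7/8}$. Then
\[
\E\|B^*B'-\E B^*B'\|_{\Sch_2}^2\le C,\qquad \operatorname{Var}(\tr B^*B')\le C.
\]
\end{lemma}

\begin{proof}
View $w(k)=\br k^{-7/4}$, $k\in I_N$, as an even function on $(\Z/N)^2$. By Young's inequality, $\|w*w\|_{\ell^2}\le\|w\|_{\ell^{4/3}}^2\le C$. By Wick's formula, the covariance of $\overline{\zeta([k-l])}\zeta([k-l'])$ with the same expression for $k'$ is at most $\mathbf 1_{\{k=k'\}}+\mathbf 1_{\{k+k'\equiv l+l'\}}$ in modulus. So the first quantity is at most
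\[
\sum_kw(k)^2\Bigl(\sum_{|l|\le|k|}w(l)\Bigr)^2+\|w*w\|_{\ell^2}^2\le C\sum_k\br k^{-3}+C.
\]
Finally $\tr B^*B'=\sum_j\beta_j|\zeta(j)|^2$ with $|\beta_j|\le(w*w)(j)$, so its variance is at most $2\|w*w\|_{\ell^2}^2$.
\end{proof}

\begin{proposition}\label{pro:Xi}
Set $\delta=1/64$. There is a random variable $\Xi\ge3$, not depending on $g$ or $b$, with $\E e^{\Xi/C}<\infty$ for some $C$, such that for all $N\le N'$ and all integers $s\ge1$
\[
\|X_N\|\le\Xi,\qquad \|X_N-X_{N'}\|\le\Xi N^{-\delta},\qquad
\|(s-\Delta)^{-1}\xi_N\|_\infty\le\Xi\,s^{-1/4}\log N.
\]
\end{proposition}

\begin{proof}
(i) Write $T_N=T_N^0+T_N^1$ and $T_{N'}=T_{N'}^0+T_{N'}^1$, where in both cases the first term consists of the rows with $|k|<N/4$. In these rows $k-l\in I_N$. Hence $T_N^0$ and $T_{N'}^0$ both have level $N$. By \eqref{eq:r}, the three Gaussian matrices
\begin{equation}\label{eq:three}
T_N^0-T_{N'}^0,\qquad T_N^1,\qquad T_{N'}^1
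\end{equation}
have coefficients bounded by $CN^{-2\delta}\br k^{-31/32}\br l^{-1}$.

Let $B$ be one of them. Summing the squares of the coefficients over $|l|\le|k|$ gives $\E\|J^{-2}B\|_{\Sch_2}^2\le CN^{-4\delta}$. The coefficient of $\widetilde B=J^{-1}BJ^2$ is at most $CN^{-2\delta}\br k^{-33/32}\br l^{-7/8}$. So the entries of $\E\widetilde B^*\widetilde B$ are at most $CN^{-4\delta}\br l^{-7/4}$, and Lemma~\ref{lem:wick} gives
\[
\E\|\widetilde B\|_{\Sch_4}^4=\E\|\widetilde B^*\widetilde B\|_{\Sch_2}^2\le CN^{-8\delta}.
\]

Since $T^*T=T^{0*}T^0+T^{1*}T^1$, the difference $T_N^*T_N-T_{N'}^*T_{N'}$ is a sum of four products of Gaussian matrices of equal level, each containing a factor from \eqref{eq:three}. By Lemma~\ref{lem:wick}, the centered parts of $J^2(Q_N-Q_{N'})J^2$ and of $\tau_N-\tau_{N'}$ have mean square norm at most $CN^{-4\delta}$. As for the means, $\E Q_N$ is diagonal, and
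\[
\E Q_N(l,l)=r_N(l)^2\sum_{k\preceq l}r_N(k)^2,\qquad \E\tau_N=-\frac12\sum_kr_N(k)^4.
\]
By \eqref{eq:r}, they contribute at most $CN^{-2\delta}$ to $\|X_N-X_{N'}\|$.

\medskip\noindent(ii)
A polynomial $P$ of degree at most four in Gaussian variables satisfies $\|P\|_{L^q}\le Cq^2\|P\|_{L^1}$, by hypercontractivity (see~\cite[Chapter~5]{Jan97}). Applied to the squares and fourth powers of norms in (i), this shows that $\|X_N-X_{N'}\|$ has $L^q$ norm at most $CqN^{-2\delta}$. Thus $X_N$ has a limit $X_\infty$ in every $L^q$. Summing $q$-th powers over $N$, we see that
\[
\|X_\infty\|+2\sup_NN^\delta\|X_N-X_\infty\|
\]
has $L^q$ norm at most $Cq$ for $q\ge2/\delta$. So it has an exponential moment.

\medskip\noindent(iii)
Each value of $(s-\Delta)^{-1}\xi_N$ is a centered Gaussian variable of variance at most $C/s$. For large $u$, the probability that $s^{1/4}\|(s-\Delta)^{-1}\xi_N\|_\infty>u\log N$ for some $N$ and $s$ is therefore at most
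\[
\sum_{N,s}2N^2\exp(-u^2s^{1/2}(\log N)^2/C)\le Ce^{-u}.
\]
Take for $\Xi$ the sum of $3$, of the variable in (ii) and of the smallest admissible $u$.
\end{proof}

\section{Renormalized determinant}\label{se:det}

The Schr\"odinger operator with white noise potential was constructed in~\cite{AC15,Lab19}, and lattice approximations were treated in~\cite{CGP17}. We also need its determinant, with constants polynomial in $\Xi$. We obtain both from a triangular factorization, in which $T_N$ plays the role of the paraproduct of~\cite{AC15}.

\begin{definition}
A random sequence $(x_N)$ in a normed space is \emph{controlled} if $\|x_N\|\le\Xi^C$ and $\|x_N-x_{N'}\|\le\Xi^CN^{-\delta}$ for all $N\le N'$.
\end{definition}

Controlled sequences are stable under bounded multilinear maps. They are stable under inversion when the inverses are bounded by $\Xi^C$.

\begin{proposition}\label{pro:res}
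There is a random number $M\in[1,\Xi^C]$ such that $H_N+M>0$ for all $N$, and such that the sequences
\[
G_N=(H_N+M)^{-1}\in\Sch_2,\qquad \log D_N(M),\qquad (\log D_N)'(M)
\]
are controlled. Moreover, $\|G_Nf\|_4\le C\|f\|_2$.
\end{proposition}

\begin{proof}
We omit the index $N$.

\medskip\noindent(i)
Let $P$ be the projection on the modes $|k|\le\rho$, with $\rho=(2(1+\gamma)\Xi)^{16}$. Put $T'=(1-P)T$ and $T''=PT=PTP$. On $\ell^2(I_N)$ one has
\begin{gather*}
R(H+z)R=(1+\gamma T')^*(1+\gamma T')+Q'(z),\\
Q'(z)=gQ+zR^2+\gamma(T''+T''^*)+gT''^*T''.
\end{gather*}
As $T'$ is strictly triangular, $U=(1+\gamma T')^{-1}$ has determinant one. Set $Y=RU$ and $A(z)=U^*Q'(z)U=A(0)+zY^*Y$. Since
\[
\tr Q'(z)=cz+gc^2/2-g\tau+g\tr T''^*T'',
\]
we obtain
\begin{equation}\label{eq:fact}
(H+z)^{-1}=Y(1+A(z))^{-1}Y^*,\qquad D(z)=e^{\beta(z)}\,{\det}_2(1+A(z)).
\end{equation}
Here ${\det}_2(1+A)=e^{-\tr A}\det(1+A)$, and
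\[
\beta(z)=\tr\bigl(A(z)-Q'(z)\bigr)-g\tau+g\tr T''^*T''.
\]
For real $z$, the operator $H+z$ is positive if and only if $1+A(z)$ is.

\medskip\noindent(ii)
One has $\|\gamma J^{-2}T'J^2\|\le\gamma\rho^{-1/16}\Xi\le1/2$. Hence $J^{-2}UJ^2$ and $V=J^{-2}U$ have norm at most $2$, and are controlled in operator norm. It follows that
\[
V-J^{-2}=-\gamma(J^{-2}UJ^2)(J^{-2}T')
\]
is controlled in $\Sch_2$. By \eqref{eq:r}, $RJ^2$ and $Y=RJ^2V$ are controlled in $\Sch_4$, with norm at most $C$. Since $\|PJ^2\|\le\Xi^C$, the two coefficients of the affine function $\widetilde Q(z)=J^2Q'(z)J^2$ are controlled in $\Sch_2$. Now
\[
A=V^*\widetilde QV,\qquad A-Q'=(V-J^{-2})^*\widetilde QV+J^{-2}\widetilde Q(V-J^{-2}).
\]
So the coefficients of $A(z)$ are controlled in $\Sch_2$, and those of $\beta(z)$ are controlled.

\medskip\noindent(iii)
The operator $JV=J^{-1}-\gamma(J^{-1}T'J^2)V$ has norm at most $C\Xi$. Let $u\in\ell^2(I_N)$ and $\sigma\ge1$. Splitting $Vu$ at the frequency $\sigma$ gives
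\[
\|Vu\|\le C\sigma\|Yu\|+C\sigma^{-1/16}\Xi\|u\|.
\]
Also $\br{u,A(0)u}\ge-\Xi^C\|Vu\|^2$. Taking for $\sigma$ a large power of $\Xi$, we get $\br{u,A(0)u}\ge-\frac12\|u\|^2-M\|Yu\|^2$, where $M$ is a fixed power of $\Xi$. Thus $1+A(M)\ge1/2$.

\medskip\noindent(iv)
By \eqref{eq:fact}, $G$ is controlled in $\Sch_2$. With $A=A(M)$, the quantities
\begin{align*}
\log D(M)&=\beta(M)-\int_0^1s\tr\bigl(A^2(1+sA)^{-1}\bigr)\,ds,\\
(\log D)'(M)&=\beta'(M)-\tr\bigl(A(1+A)^{-1}Y^*Y\bigr)
\end{align*}
are controlled too. Finally $Gf=RJ^2u$ with $\|u\|\le C\|f\|_2$. By the inequalities of Hausdorff--Young and H\"older, $\|Gf\|_4\le\|RJ^2u\|_{\ell^{4/3}}\le\|RJ^2\|_{\Sch_4}\|u\|$.
\end{proof}

Let $\nu_{N,1}>\nu_{N,2}\ge\cdots$ be the eigenvalues of $G_N$, completed by zeros. By the Hoffman--Wielandt inequality, the vectors $(\nu_{N,j})_j$ form a controlled sequence in $\ell^2$.

\begin{lemma}\label{lem:eig}
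One has $\nu_{N,2}\ge\Xi^{-C}$, and the sequences $\lambda_N$ and $\mu_N$ are controlled. Moreover,
\[
\lambda_N\le C\log\Xi,\qquad \|\psi_N\|_4\le\Xi^C.
\]
\end{lemma}

\begin{proof}
The bound on $X_3$ implies $|\zeta((1,0))|\le C\Xi$. Testing $H_N$ on the span of $e_0$ and $e_{(1,0)}$ then gives $\nu_{N,2}\ge(\Xi^C+C\log N)^{-1}$. Let $n$ be the first odd integer beyond a sufficiently large power of $\Xi$. For $N\ge n$ one has $|\nu_{N,2}-\nu_{n,2}|\le\Xi^Cn^{-\delta}\le\nu_{n,2}/2$. So $\nu_{N,2}\ge\Xi^{-C}$ for all $N$, and the first two eigenvalues $\nu_{N,j}^{-1}-M$ of $H_N$ are controlled.

Testing on $e_0$ gives $\lambda_N\le m^2+gc_N\le C\log N$. After enlarging the power which defines $n$, one has $|\lambda_N-\lambda_n|\le1$ for $N\ge n$. Hence $\lambda_N\le C\log\Xi$ for all $N$. The last bound follows from $\psi_N=\nu_{N,1}^{-1}G_N\psi_N$.
\end{proof}

\begin{lemma}\label{lem:comp}
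For $t\ge0$, $k\ge1$ and $n\le N$, one has
\[
|\partial_t^k\log d_N(t)|\le\frac{(\Xi+t)^C}{\mu_N^k},\qquad
|\log d_N(t)-\log d_n(t)|\le\frac{(\Xi+t)^C\,n^{-\delta}}{\min(\mu_n,\mu_N)}.
\]
\end{lemma}

\begin{proof}
Omit the index $N$, and put $y=t-\lambda-M=t-\nu_1^{-1}$. One has
\[
D(M+y)=D(M)\,e^{y(\log D)'(M)}\,{\det}_2(1+yG)
\]
and $1+y\nu_1=t\nu_1$. Therefore
\begin{multline}\label{eq:logd}
\log d(t)=\log D(M)+y(\log D)'(M)+\log\nu_1-y\nu_1\\
+\sum_{j\ge2}\bigl(\log(1+y\nu_j)-y\nu_j\bigr).
\end{multline}
For $j\ge2$ one has $1+y\nu_j\ge1-\nu_2/\nu_1=\mu\nu_2\ge\mu\,\Xi^{-C}$. Since also $\mu\le\Xi^C$, the first bound follows by differentiation. For the second, note that on the convex subset $\{1+x_j\ge\varepsilon\text{ for all }j\}$ of $\ell^2$, the gradient of $\sum_j(\log(1+x_j)-x_j)$ has norm at most $\|x\|/\varepsilon$.
\end{proof}

\section{Stability: fixed lattice}\label{se:lattice}

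Using the positivity of $\psi_N$, we give lower bounds for $d_N$ and $\mu_N$ which deteriorate slowly with $N$.

\medskip

The convexity used in the first proof is familiar from the hyperbolic sigma model (see~\cite{DSZ10}).

\begin{lemma}\label{lem:forest}
For $t\ge0$ one has $-\log d_N(t)\le C(\log N+t+|\lambda_N|)\log N$.
\end{lemma}

\begin{proof}
By continuity we may assume $t>0$. For a real function $h$ on $\Lambda_N$, put $\varphi=e^h$ and
\[
\mathcal D(h)=\det(-\Delta+\Delta\varphi/\varphi+t).
\]
Multiply this matrix on both sides by $\varphi$. The result has entries $-N^2\varphi(x)\varphi(y)$ for $x\sim y$, and row sums $t\varphi(x)^2$. By the matrix-forest theorem, its determinant is the sum, over the rooted spanning forests of $\Lambda_N$, of
\[
\prod_{\text{edges }xy}N^2\varphi(x)\varphi(y)\prod_{\text{roots }x}t\varphi(x)^2.
\]
So $\mathcal D(h)$ is a positive combination of exponentials of linear forms in $h$, and is convex. It is also invariant under the translations of $\Lambda_N$. The average of the translates of $h$ is a constant function, and Jensen's inequality gives $\mathcal D(h)\ge\det(-\Delta+t)$. For $\varphi=\psi_N$ this says that
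\[
\det(H_N-\lambda_N+t)\ge\det(-\Delta+t).
\]
Finally $\det(-\Delta+t)/\det K_N\ge tm^{-2}\prod_{k\in I_N\setminus\{0\}}(1+m^2/16|k|^2)^{-1}\ge tN^{-C}$. The statement follows from the definition of $d_N$.
\end{proof}

The spectral gap of the continuous operator is studied in~\cite{BDM22}. On the lattice we use the following bound, in which the square root is the essential feature.

\begin{lemma}\label{lem:gap}
Set $w=|\lambda_N|+\log N$. Then $-\log\mu_N\le C\sqrt w\,\log(\Xi w)$.
\end{lemma}

\begin{proof}
(i) Write $\|\nabla u\|^2=\br{u,-\Delta u}=\sum_{\text{edges }xy}(u(x)-u(y))^2$. Let $\varphi=e^h$ be the multiple of $\psi_N$ with $\int h=0$. With $\mathcal E=m^2+gc_N-\lambda_N\le Cw$, the eigenvalue equation is
\[
N^2\sum_{y\sim x}\bigl(e^{h(y)-h(x)}-1\bigr)=\gamma\xi_N(x)+\mathcal E.
\]
As $e^u-1\ge u$, it implies $\Delta h\le\gamma\xi_N+\mathcal E$. As $2\cosh u-2\ge u^2$ and $\int\xi_N=0$, its integral gives $\|\nabla h\|^2\le\mathcal E$.

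Let $\varrho\ge0$ satisfy $\int\varrho=1$. Then $|\hat\varrho(k)|\le1$. Splitting the sum at $|k|=\|\varrho\|_2$, we get $\sum_{k\ne0}|k|^{-2}|\hat\varrho(k)|^2\le C\log(2+\|\varrho\|_2)$. Hence
\begin{equation}\label{eq:avg}
\Bigl|\int h\varrho\Bigr|\le C\sqrt{w\log(2+\|\varrho\|_2)}.
\end{equation}

\medskip\noindent(ii)
Take $s=\lceil(\Xi w)^4\rceil$. Since $(s-\Delta)^{-1}$ preserves positivity,
\[
h\ge s(s-\Delta)^{-1}h-\gamma(s-\Delta)^{-1}\xi_N-\mathcal E/s.
\]
The last two terms are bounded by $C$, by Proposition~\ref{pro:Xi}. The kernel of $s(s-\Delta)^{-1}$ is a probability density of $L^2$ norm at most $C\sqrt s$. By \eqref{eq:avg},
\[
\min h\ge-C\sqrt w\,\log(\Xi w).
\]
Next take $\varrho=\psi_N^2=\varphi^2/\|\varphi\|_2^2$. The inequality $\int\varrho\log\varrho\ge0$ means that $\log\|\varphi\|_2\le\int h\varrho$. By \eqref{eq:avg} and the bound $\|\psi_N\|_4\le\Xi^C$, we get
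\[
\log\|\varphi\|_4\le C\sqrt w\,\log\Xi.
\]

\medskip\noindent(iii)
Let $u$ be real, with $\varphi u$ orthogonal to $\varphi$, and set $\bar u=\int u$. Then
\begin{gather*}
\br{\varphi u,(H_N-\lambda_N)\varphi u}=\sum_{\text{edges }xy}\varphi(x)\varphi(y)(u(x)-u(y))^2\ge e^{2\min h}\|\nabla u\|^2,\\
\|\varphi u\|_2\le\|\varphi(u-\bar u)\|_2\le\|\varphi\|_4\|u-\bar u\|_4\le C\|\varphi\|_4\|\nabla u\|,
\end{gather*}
the last step by the Hausdorff--Young inequality. Hence $\mu_N\ge e^{2\min h}/(C\|\varphi\|_4^2)$, and we conclude by (ii).
\end{proof}

\section{Stability: uniform bounds}\label{se:uniform}

We remove the dependence on $N$ by comparison with a coarser lattice, whose size is chosen in terms of the noise.

\begin{proposition}\label{pro:stab}
Let $t\ge0$ and $z=t-\lambda_N$. Then
\[
\max\bigl(\Xi+t,\ \mu_N^{-1},\ d_N(t)^{-1}\bigr)\le\exp\bigl(C|z|^{7/4}+C\,\Xi^{1/2}\bigr).
\]
\end{proposition}

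\begin{proof}
Put $\ell=\log(\Xi+t)$ and $\vartheta=\ell^2\sqrt{1+|\lambda_N|}$, so that $\vartheta\ge\ell\ge1$. Let $\kappa\ge3$ be a constant to be chosen. Until it is fixed, the constants $C$ do not depend on it. Let $n$ be the smaller of $N$ and of the first odd integer beyond $e^{\kappa\vartheta}$. Then $\log n\le2\kappa\vartheta$. Either $n=N$, or $n^{-\delta}\le e^{-\delta\kappa\vartheta}$. In both cases Lemmas~\ref{lem:eig} and~\ref{lem:comp} give
\begin{equation}\label{eq:two}
\begin{gathered}
|\lambda_N-\lambda_n|+|\mu_N-\mu_n|\le e^{(C-\delta\kappa)\vartheta},\\
|\log d_N(t)-\log d_n(t)|\le e^{(C-\delta\kappa)\vartheta}/\min(\mu_n,\mu_N).
\end{gathered}
\end{equation}

For large $\kappa$ one has $|\lambda_N-\lambda_n|\le1$, so that
\[
w=|\lambda_n|+\log n\le3\kappa\ell^2(1+|\lambda_N|).
\]
As $|\lambda_N|\le\Xi^C$, this implies $\log(\Xi w)\le C\ell\log\kappa$. By Lemma~\ref{lem:gap},
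\[
-\log\mu_n\le C\sqrt\kappa\,(\log\kappa)\,\vartheta.
\]
We can thus fix $\kappa$ so large that $\mu_n\ge e^{-\delta\kappa\vartheta/2}$, and that \eqref{eq:two} gives $\mu_N\ge\mu_n/2$ and $|\log d_N(t)-\log d_n(t)|\le1$. By Lemma~\ref{lem:forest} at level $n$, the three numbers $\ell$, $-\log\mu_N$ and $-\log d_N(t)$ are then at most
\[
C(\vartheta+t+|\lambda_N|)\,\vartheta\le C\ell^4(1+t+|\lambda_N|)^{3/2}.
\]

Finally, $t+|\lambda_N|=z+2\max(\lambda_N,0)\le|z|+C\log\Xi$ by Lemma~\ref{lem:eig}. So the last expression is at most $C(\log\Xi)^6(1+|z|)^{8/5}$. By Young's inequality this is at most $C|z|^{7/4}+C(\log\Xi)^{70}$, and $(\log\Xi)^{70}\le C\,\Xi^{1/2}$.
\end{proof}

Let $\|\eta\|_2\le1$. Then $|a_N|\le1$, $q_N\ge0$ and $|\partial_t^kq_N|\le k!\,\mu_N^{-k-1}$. Combining Lemma~\ref{lem:comp} with Proposition~\ref{pro:stab}, we get for all $k,r\ge0$
\begin{equation}\label{eq:dom}
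|\partial_t^k(q_N^rF_N)(t)|\le\gamma^{-2k-1}\exp\Bigl(C\,\Xi^{1/2}+C|z|^{7/4}-\frac{(z-b)^2}{2g}\Bigr),\qquad z=t-\lambda_N.
\end{equation}
Note that $e^{C\Xi^{1/2}}$ is integrable for every $C$.

\section{Continuum limit}\label{se:limit}

The formula of Proposition~\ref{pro:rep} holds only on the cone $\eta\ge0$, and the derivatives of its integrand at $\eta=0$ are not integrable in $t$. We compute the moments as one-sided derivatives.

\medskip

For a Schwartz function $f$ on $[0,\infty)$ and $a\ge0$, set
\begin{gather*}
\Theta(a,f)=\int_0^\infty t^{-1/2}e^{-a^2/2t}f(t)\,dt,\\
L_{2j}f=(-2)^j\int_0^\infty t^{-1/2}f^{(j)}(t)\,dt,\qquad L_{2j+1}f=-\sqrt{2\pi}\,(-2)^jf^{(j)}(0).
\end{gather*}

\begin{lemma}\label{lem:heat}
The function $\Theta(\cdot,f)$ is smooth on $[0,\infty)$, and $\partial_a^j\Theta(0,f)=L_jf$. Its derivatives of orders $2j$ and $2j+1$ are bounded by $C(\sup|f^{(j)}|+\int_0^\infty|f^{(j)}|)$.
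\end{lemma}

\begin{proof}
Let $a>0$. The kernel satisfies the heat equation $\partial_a^2=2\partial_t$, so an integration by parts gives $\partial_a^2\Theta(a,f)=-2\Theta(a,f')$. Moreover, $-\partial_a\Theta(a,f)$ is the integral of $f$ against the measure $at^{-3/2}e^{-a^2/2t}dt$. This measure has mass $\sqrt{2\pi}$, and it concentrates at $t=0$ as $a\to0$.
\end{proof}

\begin{proposition}\label{pro:mom}
For every real function $\eta$ on $\Lambda_N$ one has
\begin{equation}\label{eq:mom}
(-i)^nZ_{N,n}(\eta,\dots,\eta)=\sum_{j+2r=n}\frac{n!}{j!\,r!\,(-2)^r}\,\E\bigl[a_N^j\,L_j(q_N^rF_N)\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Both sides are homogeneous polynomials in $\eta$, so we may assume $\eta\ge0$ and $\|\eta\|_2\le1$. Then $a_N\ge0$. For $s\in[0,1]$, Proposition~\ref{pro:rep} reads
\[
Z_N(s\eta)=\E\,\Theta\bigl(sa_N,\ e^{-s^2q_N/2}F_N\bigr).
\]
By Lemma~\ref{lem:heat} and \eqref{eq:dom}, each derivative in $s$ of the expression under $\E$ is bounded by a constant times $e^{C\Xi^{1/2}}$. We may thus differentiate $n$ times at $s=0^+$, and Leibniz's rule gives \eqref{eq:mom}.
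\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (a)--(c)]
(i) Fix a sample with $\Xi<\infty$. All controlled sequences converge. In particular $\lambda_N$ is bounded, so $\inf_N\mu_N>0$ by Proposition~\ref{pro:stab} with $t=0$. By \eqref{eq:logd}, $\log d_N(t)$ and each of its derivatives have a finite limit for every $t\ge0$. Hence $F_N$ converges pointwise, with all its derivatives, and its limit $F_\infty$ is everywhere positive.

The top eigenvalue of $\lim G_N$ is simple and isolated. So the orthogonal projections $\Pi_N$ on $\psi_N$ converge in norm. By H\"older's inequality and Lemma~\ref{lem:eig},
\[
\br{\psi_N,1}=\|\psi_N\|_1\ge\|\psi_N\|_4^{-2}\ge\Xi^{-C}.
\]
Therefore $\psi_N=\Pi_N1/\|\Pi_N1\|_2$ converges to some $\psi_\infty$ with $\br{\psi_\infty,1}>0$. Put $G_N^\perp=(1-\Pi_N)G_N$ and $y=t-\lambda_N-M$. Then
\[
q_N(t)=\br{\eta,G_N^\perp(1+yG_N^\perp)^{-1}\eta}.
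\]
Take $\eta=f_N$. We see that $a_N$, $q_N(t)$ and the derivatives of $q_N(t)$ converge, uniformly for $f$ in the unit ball of $L^2(\TT;\R)$.

\medskip\noindent(ii)
Since $\lambda_N$ is bounded, \eqref{eq:dom} allows us to pass to the limit in the integrals over $t$. So $a_N^jL_j(q_N^rF_N)$ converges almost surely, uniformly in $f$. By \eqref{eq:dom} and Lemma~\ref{lem:heat}, it is bounded by a constant times $e^{C\Xi^{1/2}}$. By \eqref{eq:mom}, dominated convergence and polarization, $Z_{N,n}$ converges in norm. In particular,
\[
Z_N\longrightarrow Z=\E\int_0^\infty t^{-1/2}F_\infty(t)\,dt\in(0,\infty).
\]
As $Z_N>0$ by Proposition~\ref{pro:rep}, this proves (a) and the convergence in (b).

The right hand side of \eqref{eq:mom} is real. The form $S_{N,n}$ is invariant under translations by $\Lambda_N$. Every point of $\TT$ is a limit of points $x_N\in\Lambda_N$, and translations act continuously on $L^2(\TT)$. So $S_n$ is translation invariant, which completes (b).

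\medskip\noindent(iii)
By invariance, $S_1(f)=S_1(1)\int_\TT f$. For $n=1$, the limit of \eqref{eq:mom} gives $S_1(1)=-i\alpha$ with
\[
\alpha=\sqrt{2\pi}\,Z^{-1}\,\E\bigl[\br{\psi_\infty,1}F_\infty(0)\bigr]>0.\qedhere
\]
\end{proof}

\section{Perturbation series}\label{se:pert}

It remains to compare the limit with the Feynman expansion. In this section $b=0$ and $g\le1$.

\medskip

Denote by $\E_0$ the expectation for the real Gaussian field on $\Lambda_N$ with covariance $K_N^{-1}$.

\begin{proposition}\label{pro:pert}
For all $n$ and $k_0$ one has, uniformly in $N$ and in $\|\eta\|_2\le1$,
\[
Z_{N,n}(\eta,\dots,\eta)=\sum_{k<k_0}\frac{g^k}{8^kk!}\,\E_0\Bigl[\phi(\eta)^n\Bigl(\int\wick{\phi^4}\Bigr)^k\Bigr]+O(g^{k_0}).
\]
\end{proposition}

\begin{proof}
(i) The identities \eqref{eq:fact} also hold with $P=0$. They hold for complex $\gamma$ and $z$, if $U^*$ is read as $(1+\gamma T^*)^{-1}$ and $g$ as $\gamma^2$. Let $\varepsilon>0$ be a small constant, and assume $|\gamma|\Xi+|z|\le\varepsilon$. Part (ii) of the proof of Proposition~\ref{pro:res} then gives $\|Y\|\le C$, $\|A(z)\|_{\Sch_2}\le1/2$ and $|\beta(z)|\le C$. So $D_N(z)^{-1/2}$ and $(H_N+z)^{-1}$ are holomorphic in $(\gamma,z)$ and bounded by $C$ in this region. At its real points $H_N+z>0$.

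\medskip\noindent(ii)
On the event $\Omega=\{\gamma\Xi\le\varepsilon/4\}$ one thus has $\lambda_N>\varepsilon/2$. Choose a smooth function $\chi$ supported in $[-\varepsilon/4,\varepsilon/4]$ and equal to $1$ near $0$. Replace $F_N(t)$ in \eqref{eq:mom} by $\mathbf 1_\Omega\,\chi(t-\lambda_N)F_N(t)$. The difference vanishes unless $\Xi>\varepsilon/4\gamma$ or $|z|\ge1/C$. By \eqref{eq:dom} and Proposition~\ref{pro:Xi}, the error is $O(g^\infty)$.

The new function vanishes near $t=0$, so the derivatives in $s$ which led to \eqref{eq:mom} can be taken under the integral in $t$. For odd $n$ we get $Z_{N,n}=O(g^\infty)$. For $n=2r$, write $z=\gamma x$ with $x$ a standard Gaussian variable independent of $\zeta$. We get
\begin{gather*}
Z_{N,n}(\eta,\dots,\eta)=\E\bigl[\mathbf 1_\Omega\,\chi(\gamma x)\,\Psi(\gamma)\bigr]+O(g^\infty),\\
\Psi(\gamma)=(2r-1)!!\ D_N(\gamma x)^{-1/2}\,\br{\eta,(H_N+\gamma x)^{-1}\eta}^r.
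\end{gather*}
By (i), $\Psi$ is holomorphic and bounded for $|\gamma|\le\varepsilon/(\Xi+|x|)$, and the cutoffs keep $\gamma$ within half of this radius. Apply Taylor's formula with Cauchy's estimates. Since $\Xi+|x|$ has moments of all orders, the cutoffs can be removed from each term at a cost $O(g^\infty)$. This gives a uniform asymptotic expansion in $\gamma$, whose coefficients are the expectations of the Taylor coefficients of $\Psi$.

\medskip\noindent(iii)
For fixed $N$, $\xi_N$, $x$ and small $\gamma$, Gaussian integration gives
\[
\Psi(\gamma)=\E_0\Bigl[\phi(\eta)^n\exp\Bigl(-\frac12\int\bigl(\gamma(\xi_N+x)+gc_N\bigr)\wick{\phi^2}-\frac{gc_N^2}4\Bigr)\Bigr].
\]
The Taylor coefficients of the exponential are polynomials, so we may average them first over the lattice white noise $\xi_N+x$. This yields the Taylor coefficients of
\[
\exp\Bigl(\frac g8\int\bigl((\wick{\phi^2})^2-4c_N\wick{\phi^2}-2c_N^2\bigr)\Bigr)=\exp\Bigl(\frac g8\int\wick{\phi^4}\Bigr).\qedhere
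\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (d)]
The left hand side in Proposition~\ref{pro:pert} converges for every $g$, and the remainders are uniform. By induction on $k$ each coefficient converges, and the expansion passes to the limit. The limits of these lattice coefficients are the Feynman coefficients of $\phi^4_2$. They vanish for odd $n$, so $\alpha=O(g^\infty)$. The fourth cumulant of $\phi(1)$ is $3m^{-8}g+O(g^2)$, which is nonzero for small $g$.
\end{proof}

\appendix

\section{Link with the transfer operator}\label{se:transfer}

The interest in $\PT$-symmetric models comes from the expectation that their energies are real~\cite{BB98,ABS22}. Theorem~\ref{thm:pos} confirms this for the bottom of the spectrum, on a finite spatial lattice of any dimension.

\medskip

Let $A$ be as in Section~\ref{se:laplace}, and put $u(\phi)=\frac12\phi\cdot A\phi-\frac g8\sum_x\phi_x^4$. For $\beta>0$, the transfer operator on $L^2(\Gamma^n,|d\phi|)$ is
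\[
\mathcal Tf(\phi)=\int_{\Gamma^n}\exp\Bigl(-\frac{u(\phi)+u(\phi')}2-\frac\beta2\sum_x(\phi_x-\phi_x')^2\Bigr)f(\phi')\,d\phi'.
\]
It is a Hilbert--Schmidt operator. Its nonzero eigenvalues $\sigma_j$ define the energies $-\log\sigma_j$.

\begin{proposition}
The spectral radius of $\mathcal T$ is positive and is an eigenvalue. Thus one of the energies with smallest real part is real.
\end{proposition}

\begin{proof}
For $k\ge3$, the number $\tr\mathcal T^k$ is an integral \eqref{eq:int} in $nk$ variables, with $\eta=0$, whose matrix has nonpositive off-diagonal entries. So it is positive. By Lidskii's theorem it equals $\sum_j\sigma_j^k$. Hence nonzero eigenvalues exist, and for small $z$
\[
\sum_{k\ge3}z^k\tr\mathcal T^k=\sum_j\frac{(z\sigma_j)^3}{1-z\sigma_j}.
\]
The right hand side is meromorphic on $\C$, with poles exactly at the points $1/\sigma_j$. By Pringsheim's theorem, the radius of convergence of the left hand side is one of these poles.
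\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS22} W.-Y. Ai, C. M. Bender and S. Sarkar, \emph{$\PT$-symmetric $-g\varphi^4$ theory}, Phys. Rev. D \textbf{106} (2022), 125016.

\bibitem{AC15} R. Allez and K. Chouk, \emph{The continuous Anderson hamiltonian in dimension two}, arXiv:1511.02718.

\bibitem{BDM22} I. Bailleul, N. V. Dang and A. Mouzard, \emph{Analysis of the Anderson operator}, arXiv:2201.04705.

\bibitem{BB98} C. M. Bender and S. Boettcher, \emph{Real spectra in non-Hermitian Hamiltonians having $\PT$ symmetry}, Phys. Rev. Lett. \textbf{80} (1998), 5243--5246.

\bibitem{BBC06} C. M. Bender, D. C. Brody, J.-H. Chen, H. F. Jones, K. A. Milton and M. C. Ogilvie, \emph{Equivalence of a complex $\PT$-symmetric quartic Hamiltonian and a Hermitian quartic Hamiltonian with an anomaly}, Phys. Rev. D \textbf{74} (2006), 025016.

\bibitem{BMY01} C. M. Bender, P. N. Meisinger and H. Yang, \emph{Calculation of the one-point Green's function for a $-g\phi^4$ quantum field theory}, Phys. Rev. D \textbf{63} (2001), 045001.

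\bibitem{BMS00} C. M. Bender, K. A. Milton and V. M. Savage, \emph{Solution of Schwinger--Dyson equations for $\PT$-symmetric quantum field theory}, Phys. Rev. D \textbf{62} (2000), 085001.

\bibitem{BG93} V. Buslaev and V. Grecchi, \emph{Equivalence of unstable anharmonic oscillators and double wells}, J. Phys. A \textbf{26} (1993), 5541--5549.

\bibitem{CGP17} K. Chouk, J. Gairing and N. Perkowski, \emph{An invariance principle for the two-dimensional parabolic Anderson model with small potential}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{5} (2017), 520--558.

\bibitem{DSZ10} M. Disertori, T. Spencer and M. R. Zirnbauer, \emph{Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Comm. Math. Phys. \textbf{300} (2010), 435--486.

\bibitem{GK85} K. Gaw\c{e}dzki and A. Kupiainen, \emph{Non-trivial continuum limit of a $\phi^4_4$ model with negative coupling constant}, Nuclear Phys. B \textbf{257} (1985), 474--504.

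\bibitem{HK26} Y. Hatsuda and K. Kikuchi, \emph{Tensor network formulation of $\PT$-symmetric quantum field theory}, arXiv:2608.04387.

\bibitem{Jan97} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{JM06} H. F. Jones and J. Mateo, \emph{Equivalent Hermitian Hamiltonian for the non-Hermitian $-x^4$ potential}, Phys. Rev. D \textbf{73} (2006), 085002.

\bibitem{Lab19} C. Labb\'e, \emph{The continuous Anderson hamiltonian in $d\le3$}, J. Funct. Anal. \textbf{277} (2019), 3187--3235.

\bibitem{LWPR23} S. Lawrence, R. Weller, C. Peterson and P. Romatschke, \emph{Instantons, analytic continuation, and $\PT$-symmetric field theory}, arXiv:2303.01470.

\bibitem{LW20} G. Letac and J. Weso{\l}owski, \emph{Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral}, J. Multivariate Anal. \textbf{175} (2020), 104559.

\bibitem{Nel66} E. Nelson, \emph{A quartic interaction in two dimensions}, in: Mathematical theory of elementary particles, MIT Press, 1966, 69--73.

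\bibitem{Rom23} P. Romatschke, \emph{Negative coupling $\phi^4$ on the lattice}, PoS LATTICE2023 (2024), 367.

\bibitem{Rom26} P. Romatschke, \emph{Variational solution of non-Hermitian quantum field theory in two dimensions}, arXiv:2609.19798.

\bibitem{STZ17} C. Sabot, P. Tarr\`es and X. Zeng, \emph{The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs}, Ann. Probab. \textbf{45} (2017), 3967--3986.

\bibitem{SZ19} C. Sabot and X. Zeng, \emph{A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs}, J. Amer. Math. Soc. \textbf{32} (2019), 311--349.

\end{thebibliography}

\end{document}
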